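\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm U}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\q}{\mathbf q}
\newcommand{\F}{\mathcal F}
\newcommand{\Y}{\mathcal Y}
\newcommand{\N}{\mathcal N}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Ro}{\mathring R}

\begin{document}

\title[Einstein metrics on Bazaikin spaces]
{Einstein metrics on Bazaikin spaces and compact non-K\"ahler Ricci solitons}
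\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Bazaikin space whose defining circle is close in direction to that of the Berger space carries two Einstein metrics, one of them of positive sectional curvature. This gives infinitely many homotopy types of simply connected, uniformly positively pinched Einstein $13$-manifolds. By deforming the circle in the same way on a product of two spheres, we also construct compact irreducible shrinking Ricci solitons that are neither Einstein nor K\"ahler, in every odd dimension at least $7$.
\end{abstract}

\subjclass[2020]{Primary 53C25, 53C20; Secondary 53C30, 53E20}
\maketitle
\tableofcontents

\section{Background and the Main Theorems}

Few closed manifolds are known to carry a metric that is both Einstein and positively curved. The known infinite families occur in dimension $7$. There the Aloff--Wallach spaces are Einstein by work of Wang \cite{Wa}, and infinitely many Eschenburg spaces are Einstein by work of Boyer, Galicki and Mann \cite{BGM}; see \cite{Pu,De} for the sectional curvature of these families. Kreck and Stolz introduced their invariants to classify another family of Einstein $7$-manifolds, the homogeneous circle quotients of $S^5\times S^3$ \cite{KS1}, and then applied them to the Aloff--Wallach spaces \cite{KS2}.

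The other classical infinite family in positive curvature is due to Bazaikin \cite{Ba}. Let $\q=(q_0,\dots,q_5)$ be odd integers with sum zero such that
\begin{equation}\label{free}
\gcd(q_i+q_j,\,q_k+q_l)=2\qquad\text{for all distinct }i,j,k,l.
\end{equation}
The Bazaikin space
\[
\mathcal B_\q=\operatorname{diag}(z^{q_0},\dots,z^{q_5})\backslash\SU(6)/\Sp(3)
\]
is then a simply connected, non-spin $13$-manifold. The group $H^6(\mathcal B_\q;\Z)$ has order $|\sigma_3(\q)|/8$, where $\sigma_3$ is the third elementary symmetric function. If $q_i+q_j>0$ for $1\le i<j\le5$, then $\mathcal B_\q$ admits positive sectional curvature. The tuple $\q^0=(-5,1,1,1,1,1)$ gives the Berger space $B^{13}=\SU(5)/\Sp(2)\cdot S^1$. Florit and Ziller \cite{FZ} showed that it is the only member of this positively curved family with the homotopy type of a homogeneous space.

Fang and Shen \cite{FS} have recently classified the Bazaikin spaces with $5\nmid\sigma_3(\q)$ up to homeomorphism. This carries the topological side of the work of Kreck and Stolz to dimension $13$. The Einstein side has been missing: to our knowledge, $B^{13}$ was the only Bazaikin space known to admit an Einstein metric. The recent constructions of positive curvature in \cite{BH,GFL,Ot} do not address the Einstein equation. Our first result is the following.

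\begin{theorem}\label{main}
There are $\varepsilon,\delta>0$ such that every Bazaikin space $\mathcal B_\q$ with
\[
|q_i/q_j-1|<\varepsilon\qquad(1\le i,j\le5)
\]
carries two non-homothetic Einstein metrics. One of them satisfies $\delta\le\sec\le1$.
\end{theorem}

\begin{corollary}\label{infinite}
There are infinitely many homotopy types of closed simply connected Einstein $13$-manifolds with $\delta\le\sec\le1$ that contain no homogeneous space.
\end{corollary}

We know of no earlier inhomogeneous, simply connected, positively curved Einstein manifold outside dimension $7$. Since $\mathcal B_\q$ is simply connected and not spin, these metrics are not Sasaki--Einstein.

The proof treats $\q$ as a real parameter and deforms the Einstein metrics of $B^{13}$, which turn out to be nondegenerate. The same deformation is of interest at a degenerate Einstein metric. For $n\ge2$, odd $m\ge3$ and coprime $j,\ell>0$, put
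\[
X_{j,\ell}=(S^{2n+1}\times S^m)/S^1,\qquad z\cdot(x,y)=(z^\ell x,z^jy).
\]
These manifolds have homogeneous Einstein metrics \cite{WZ}. For $(n,m)=(2,3)$ they are the manifolds classified in \cite{KS1}. Recall that a shrinking Ricci soliton is a solution of $\Ric+\nabla^2f=\Lambda g$ with $\Lambda>0$.

\begin{theorem}\label{soliton}
If $j/\ell$ is sufficiently small, depending on $n$ and $m$, then $X_{j,\ell}$ carries a shrinking Ricci soliton that is not Einstein, not K\"ahler and not a Riemannian product. In particular, closed simply connected solitons of this kind exist in every odd dimension at least $7$, and $S^2\times S^5$ carries infinitely many that are pairwise non-homothetic.
\end{theorem}

Whether a compact shrinking soliton can be anything other than a product of Einstein and K\"ahler ones is a well-known question; see the survey \cite{Cao}. Theorem \ref{soliton} answers it, and we are not aware of an earlier example. Both theorems are perturbative. The constants are not explicit, and we do not decide whether every Bazaikin space is Einstein.

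Several ingredients come from earlier work. The slope of a circle is treated as a continuous parameter in \cite{Wa,WZ,Pu}, as is the Reeb field in Sasakian geometry. The use of Casimir operators to study the Einstein operator goes back to Koiso \cite{Ko}, and Schwahn \cite{Sch} developed it for normal homogeneous spaces. Our metrics are not normal. The deformation theory of solitons is due to Podest\`a and Spiro \cite{PS} and Kr\"oncke \cite{Kr}. In \cite{Kr} a cubic term obstructs the deformation of complex projective spaces. Here the corresponding term produces the solitons.

Section \ref{reduction} fixes conventions and gives a finite-dimensional reduction, and Section \ref{outline} outlines the argument. Sections \ref{circle}--\ref{operator} concern the Bazaikin spaces. Section \ref{lens} concerns $X_{j,\ell}$ and depends only on Section \ref{reduction}. The main theorems are proved in Section \ref{proofs}.

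\section{Conventions and a reduction of the soliton equation}\label{reduction}

We write $R(X,Y,Z,W)=\langle R(X,Y)Z,W\rangle$, with $R(X,Y,Y,X)$ the unnormalized sectional curvature, and $\Delta=\tr\nabla^2$. For a symmetric $2$-tensor $h$ and an orthonormal basis $E_i$ put
\[
(\Ro h)(X,Y)=\sum R(X,E_i,E_j,Y)h(E_i,E_j),\qquad L=\nabla^*\nabla-2\Ro .
\]
We call $L$ the Einstein operator. If $\Ric=\Lambda g$, then $L+2\Lambda$ is the Lichnerowicz Laplacian. In that case $L$ preserves the trace-free and the divergence-free tensors, and it corresponds to $-(\Delta+2\Lambda)$ under the maps $h\mapsto\tr h$, $\phi\mapsto\phi g$ and $\phi\mapsto\nabla^2\phi$; see \cite{Be}.

Let $(M^D,g_0)$ be closed with $\Ric=\Lambda g_0$, $\Lambda>0$, and fix a compact group of isometries. In this section all tensors are invariant under that group. For a metric $g$ and a function $w$, define $f$ by $e^{-f}dV_g=e^{-w}dV_{g_0}$, and put
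\begin{equation}\label{functional}
\F(g,w)=\int_M\bigl(\scal+|\nabla f|^2+2\Lambda f-(D-2)\Lambda\bigr)e^{-f}dV_g .
\end{equation}
Perelman's variation formula \cite[\S1.1]{Pe} gives
\begin{equation}\label{variation}
d\F(h,\dot w)=-\int_M\bigl(\langle\rho,h\rangle+\varsigma\dot w\bigr)e^{-f}dV_g,
\end{equation}
where
\[
\rho=\Ric+\nabla^2f-\Lambda g,\qquad
\varsigma=\scal+2\Delta f-|\nabla f|^2+2\Lambda f-D\Lambda .
\]
Thus $(g_0,0)$ is critical, and every critical point is a soliton. We work with pairs of class $C^{4,1/2}$. A soliton of this class is smooth in harmonic coordinates, by elliptic regularity as in \cite{DK}, and these coordinates define a smooth structure diffeomorphic to the given one.

\begin{definition}\label{admissible}
A family $\F_p$ of functionals near $(g_0,0)$, with $p$ near $0$ in a finite-dimensional space and $\F_0=\F$, is \emph{admissible} if the following hold.
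\begin{enumerate}
\item The $L^2(g_0)$-gradient of $\F_p$ is a smooth function of $(p,g,w)$ with values in $C^{2,1/2}$.
\item For every invariant vector field $X$, the differential of $\F_p$ at $(g,w)$ vanishes on a variation with metric component $\Theta X$. Here $\Theta$ is a first-order operator whose coefficients tend uniformly to those of $X\mapsto\mathcal L_Xg_0$ as $(p,g,w)\to(0,g_0,0)$.
\end{enumerate}
\end{definition}

Let $\mathcal S$ be the space of pairs $(h,w)$ with $\operatorname{div}_{g_0}h=0$, and identify $(h,w)$ with $(g_0+h,w)$. Put
\[
\mathcal K=\{(h,0)\in\mathcal S:Lh=0\},
\]
and let $\mathcal S'$ be the orthogonal complement of $\mathcal K$ in $\mathcal S$.

\begin{proposition}\label{LS}
Let $\F_p$ be admissible. For small $p$ and $k\in\mathcal K$ there is a smooth function $y(p,k)\in\mathcal S'$, with $y(0,0)=0$, such that $d\F_p$ vanishes on $\mathcal S'$ at $k+y(p,k)$. If $k$ is a small critical point of
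\[
\Phi(p,k)=\F_p(k+y(p,k)),
\]
then $k+y(p,k)$ is a critical point of $\F_p$.
\end{proposition}

\begin{proof}
Let $(h,w)\in\mathcal S$, so that $\dot f=w+\frac12\tr h$. The standard variation formulas \cite[1.174]{Be} give
\[
\dot\rho=\tfrac12Lh+\nabla^2w,\qquad\dot\varsigma=2(\Delta+\Lambda)w .
\]
The orthogonal projection to $\mathcal S$ removes $\nabla^2w$, and $\Delta+\Lambda$ is invertible by Lichnerowicz's eigenvalue estimate. So the projected gradient has invertible derivative along $\mathcal S'$, and the implicit function theorem gives $y$.

At a critical point of $\Phi$, the differential $d\F_p$ vanishes on all of $\mathcal S$. By the Berger--Ebin decomposition the gradient is then $(\mathcal L_Xg_0,0)$, where $X$ is invariant and orthogonal to the Killing fields. Condition (2) gives
\[
0=\langle\mathcal L_Xg_0,\Theta X\rangle_{L^2}\ge\|\mathcal L_Xg_0\|_{L^2}^2-o(1)\|X\|_{H^1}^2 .
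\]
By Korn's inequality, $X=0$ when $p$ and $k$ are small.
\end{proof}

\section{Outline of the Proofs}\label{outline}

\noindent\textbf{Step 1. Real slopes.}
The spaces $\mathcal B_\q$ are different manifolds, but all are quotients of $\SU(6)/\Sp(3)$ by one-parameter subgroups of one torus. For torus-invariant metrics, their Einstein equations form a smooth family of equations on $B^{13}$ (Section \ref{circle}).

\medskip\noindent\textbf{Step 2. Nondegeneracy.}
The space $B^{13}$ has two invariant Einstein metrics, with parameters $(5\mp\sqrt7)/18$. The first is positively curved (Section \ref{berger}). For this metric we show that $L$ is invertible, by an estimate for large representations of $\SU(5)$ and a computation for the adjoint representation. Galois conjugation then gives the same for the second metric (Section \ref{operator}).

\medskip\noindent\textbf{Step 3. Bifurcation.}
For small $j/\ell$, the manifold $X_{j,\ell}$ is locally close to $\CP^n\times S^m$, where $\mathcal K$ has dimension $2$. We compute the leading part of $\Phi$, a cubic polynomial. It has nondegenerate critical points at which the potential $f$ is not constant (Section \ref{lens}).

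\section{Deforming the circle}\label{circle}

Let a torus $T$ act on a closed oriented manifold $P$. Call $\xi\in\mathfrak t$ \emph{free} if it generates a circle that acts freely modulo a finite ineffective kernel. In that case write $P/\xi$ for the quotient.

\begin{proposition}\label{deform}
Let $\xi_0$ be free, and let $g_0$ be a $T$-invariant metric on $M=P/\xi_0$ with $\Ric=\Lambda g_0$, $\Lambda>0$ and $\ker L=0$. Then $P/\xi$ carries an Einstein metric for every free $\xi$ sufficiently close to $\xi_0$. The minimum and the maximum of its sectional curvature tend to those of $g_0$ as $\xi\to\xi_0$.
\end{proposition}

\begin{proof}
Choose a $T$-invariant $1$-form $\theta$ on $P$ with $\theta(\xi_0)=1$, and put $\mathcal H=\ker\theta$. For every $\xi$ near $\xi_0$, free or not, we have $\theta(\xi)>0$, and hence
\[
TP/\mathbb R\xi_0\cong\mathcal H\cong TP/\mathbb R\xi .
\]
This identifies $T$-invariant tensors on $M$ with $T$-invariant tensors on $TP/\mathbb R\xi$. The latter descend to the local orbit spaces of $\xi$.

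A $T$-invariant metric $g$ on $M$ thus defines metrics on these local orbit spaces. Their curvature tensors, and the Hessians of invariant functions, are again $T$-invariant, so we may regard them as tensors on $M$. They are computed from the Koszul formula, with brackets projected to $\mathcal H$ along $\xi$. Hence they depend smoothly on $\xi$ and on the $2$-jets of the data, and for $\xi=\xi_0$ they are the usual ones.

Let $\mu$ be the transverse volume form of $g$, so that $\iota_\xi\mu=0$, and put $\theta_\xi=\theta/\theta(\xi)$. Define $\F_\xi$ by integrating the transverse version of the integrand of \eqref{functional} against $\theta_\xi\wedge\mu$, with the constant factor that makes $\F_{\xi_0}=\F$. For an invariant transverse field $X$, the top-degree form $d\theta_\xi\wedge\iota_X\mu$ is annihilated by $\iota_\xi$, so it is zero. Stokes' theorem therefore gives $\int_P(\operatorname{div}X)\,\theta_\xi\wedge\mu=0$. Consequently \eqref{variation} holds for $\F_\xi$, with the transverse $\rho$ and $\varsigma$.

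The horizontal lift of an invariant vector field on $M$ has a flow that commutes with $T$. The form $\theta_\xi\wedge\mu$ depends only on $\xi$ and $\mu$, so this flow preserves $\F_\xi$. This is condition (2) of Definition \ref{admissible}, with $\Theta X$ the transverse Lie derivative of $g$.

Since $\mathcal K=0$, Proposition \ref{LS} gives critical points $(g_\xi,w_\xi)$ that tend to $(g_0,0)$ in $C^{4,1/2}$. They satisfy $\rho=0$ and $\varsigma=0$, and so
\[
0=\varsigma-\tr\rho=(\Delta-\nabla f\cdot\nabla+2\Lambda)f .
\]
On invariant functions, the operator in parentheses is close to $\Delta_{g_0}+2\Lambda$. The latter is invertible because $L$ is. Hence $f=0$ and $g_\xi$ is transversally Einstein. If $\xi$ is free, then $g_\xi$ is a metric on $P/\xi$.
\end{proof}

\section{The curvature of the Berger space}\label{berger}

Put $G=\SU(5)$, $K=\mathrm S(\U(4)\times\U(1))$ and $H=\Sp(2)\cdot S^1$, where $S^1$ is the center of $K$. With respect to $Q(X,Y)=-\frac12\tr XY$ we have orthogonal splittings
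\[
\mathfrak k=\mathfrak h\oplus\fv,\qquad\mathfrak g=\mathfrak k\oplus\fp,\qquad\fm=\fv\oplus\fp .
\]
Here $\fp=\mathbb C^4$, with complex structure $I$, and $G/K=\CP^4$ has curvature between $1$ and $4$. Since $\mathfrak{su}(4)=\mathfrak{spin}(6)$ and $\mathfrak{sp}(2)=\mathfrak{spin}(5)$, the space $\fv$ has a basis $J_1,\dots,J_5$ of anticommuting complex structures on $\fp$ that commute with $I$. The products $J_aJ_b$, $a<b$, form a basis of $\mathfrak{sp}(2)$. These fifteen elements are $Q$-orthogonal and have square norm $2$. The central element of $\mathfrak k$ that acts as $I$ has square norm $2/5$.

For $\tau>0$ put
\[
g_\tau=8\tau\,Q|_\fv+Q|_\fp,\qquad\alpha=\sqrt\tau,\qquad\beta=\frac1{4\alpha}-\alpha .
\]
The vectors $e_a=J_a/4\alpha$ are $g_\tau$-orthonormal. We regard tensor fields on $G/H$ as $H$-equivariant functions on $G$. Then $\nabla_X=\partial_X+\Gamma_X$ for $X\in\fm$, where $\partial_X$ is the left-invariant derivative and, for $x,y\in\fp$,
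\begin{equation}\label{gamma}
\begin{gathered}
\Gamma_{e_a}e_b=0,\qquad\Gamma_{e_a}x=\beta J_ax,\\
\Gamma_xe_a=-\alpha J_ax,\qquad\Gamma_xy=\alpha\sum_a\langle J_ax,y\rangle e_a .
\end{gathered}
\end{equation}
Indeed, these maps are skew and satisfy $\Gamma_XY-\Gamma_YX=[X,Y]_\fm$.

The curvature is $R(X,Y)=[\Gamma_X,\Gamma_Y]-\Gamma_{[X,Y]_\fm}-\operatorname{ad}[X,Y]_{\mathfrak h}$. Components with an odd number of arguments in $\fp$ vanish, and $\fv$ has constant curvature $1/4\tau$. For $a\ne b$ we find
\begin{equation}\label{curvature}
\begin{gathered}
R(x,e_a)e_a=\tau x,\qquad R(x,e_a)e_b=(\tfrac12-\tau)J_aJ_bx,\\
R(e_a,e_b)x=-(1-2\tau)J_aJ_bx,\\
R(x,y,y,x)=|x\wedge y|^2+3\langle Ix,y\rangle^2-3\tau\sum_a\langle J_ax,y\rangle^2 .
\end{gathered}
\end{equation}
The last line is O'Neill's formula for $G/H\to\CP^4$.

The Ricci curvature is $1/\tau+8\tau$ on $\fv$ and $10-10\tau$ on $\fp$. So $g_\tau$ is Einstein exactly when
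\begin{equation}\label{einstein}
\frac1\tau=10-18\tau,\qquad\text{that is,}\qquad\tau=\tau_\pm=\frac{5\pm\sqrt7}{18},
\end{equation}
and then $\Lambda=10-10\tau$. The sectional curvature of $g_\tau$ is studied in \cite{Pu}. We include a proof of what we need.

\begin{lemma}\label{positive}
The metric $g_{\tau_-}$ has positive sectional curvature, and $g_{\tau_+}$ has a plane of negative curvature.
\end{lemma}

\begin{proof}
Let $X=u+x$ and $Y=v+y$, where $u=\sum u_ae_a$, $v=\sum v_ae_a$ and $x,y\in\fp$. Put $J_u=\sum u_aJ_a$, and let $\varpi\in\Lambda^2\fv$ have components $\langle J_aJ_bx,y\rangle$, $a<b$. The unnormalized curvature of $\CP^4$ is
\[
Q([x,y],[x,y])=\tfrac12|\varpi|^2+\tfrac12\sum\langle J_ax,y\rangle^2+\tfrac52\langle Ix,y\rangle^2 .
\]
Together with \eqref{curvature}, this gives
\begin{align*}
R(X,Y,Y,X)={}&\tfrac1{4\tau}|u\wedge v|^2+(3-8\tau)\langle u\wedge v,\varpi\rangle+\tfrac12|\varpi|^2\\
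&+(\tfrac12-3\tau)\sum\langle J_ax,y\rangle^2+\tfrac52\langle Ix,y\rangle^2+\tau|J_vx-J_uy|^2 .
\end{align*}
We have $\frac18<\tau_-<\frac16$ and $1-2\tau(3-8\tau)^2=(1-2\tau)(1-8\tau)^2$. So for $\tau=\tau_-$ the first line is positive definite in $(u\wedge v,\varpi)$, and the remaining coefficients are positive. If the sum vanishes, then $u\wedge v=0$, $x\wedge y=0$ and $J_vx=J_uy$. After a change of basis we may assume $v=0$. Then $u=0$ or $y=0$, and in both cases $X\wedge Y=0$.

Since $IJ_1$ is symmetric and trace-free, there is a unit vector $x$ with $Ix\perp J_1x$. The plane $x\wedge J_1x$ has curvature $1-3\tau$, which is negative for $\tau=\tau_+$.
\end{proof}

\section{The Einstein operator of the Berger space}\label{operator}

The goal of this section is the following result.

\begin{theorem}\label{nondegenerate}
The Einstein operators of $g_{\tau_-}$ and $g_{\tau_+}$ are invertible.
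\end{theorem}

Until the last subsection we take $\tau=\tau_-$, so that
\begin{equation}\label{numbers}
0.13<\tau<0.131,\qquad\beta^2<0.11,\qquad0.95<\frac1{8\tau}<1,\qquad2\Lambda<17.4 .
\end{equation}

The operator $L$ preserves each $G$-isotypic component. The center of $G$ acts trivially, so the highest weights that occur are integer vectors $\lambda_1\ge\dots\ge\lambda_5$ with sum zero. The Casimir constant with respect to $Q$ is
\[
C=2\sum\lambda_i^2+8(\lambda_1-\lambda_5)+4(\lambda_2-\lambda_4).
\]
It equals $0$ for the trivial representation and $20$ for the adjoint one. Otherwise it is at least $32$.

\subsection{The algebraic terms}

We identify symmetric tensors with symmetric endomorphisms of $\fm$, on which $\Gamma_X$ acts by commutator. Let $x_i$ be an orthonormal basis of $\fp$, and put
\[
\N_\fv h=-\sum[\Gamma_{e_a},[\Gamma_{e_a},h]],\qquad
\N_\fp h=-\sum[\Gamma_{x_i},[\Gamma_{x_i},h]],\qquad\N=\N_\fv+\N_\fp .
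\]
For $\psi\in\fp^5$ put $h_\psi=\sum(e_a\otimes\psi_a+\psi_a\otimes e_a)$. If $\psi_a=J_a\chi$ for all $a$, we write $h_\psi=M(\chi)$. Let $\Pi_\fv$ and $\Pi_\fp$ be the two projections.

\begin{lemma}\label{table}
The trace-free tensors form the orthogonal sum of the following $H$-modules $W_j$, with $\dim W_j=j$. On each of them, the Casimir operator $c$ of $H$ and the operators $\N_\fv$, $\N_\fp$, $\Ro$ act by the scalars shown.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|l|cccc}
&&c&\N_\fv&\N_\fp&\Ro\\\hline
W_1&\mathbb R(8\Pi_\fv-5\Pi_\fp)&0&0&26\tau&10-23\tau\\
W_{14}&S^2_0\fv&20&0&16\tau&-1/4\tau\\
W_8&\{M(\chi)\}&15/2&5\beta^2&7\tau&6-13\tau\\
W_{32}&\{h_\psi:\sum J_a\psi_a=0\}&35/2&5\beta^2&17\tau&2\tau-3/2\\
W_5&\operatorname{span}\{IJ_a\}&8&16\beta^2&10\tau&2+9\tau\\
W_{10}&\operatorname{span}\{IJ_aJ_b:a<b\}&12&8\beta^2&10\tau&2-3\tau\\
W_{20}&\{h\in S^2\fp:hI=-Ih\}&22&12\beta^2&10\tau&3\tau-4
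\end{array}
\]
\end{lemma}

\begin{proof}
On the $\Sp(2)$-modules of dimensions $4,5,10,14,16$ the Casimir constants are $5,8,12,20,15$. The circle factor adds $5/2$ on $W_8$ and $W_{32}$, and $10$ on $W_{20}$.

By \eqref{gamma}, $-\sum\Gamma_{x_i}^2=8\tau\Pi_\fv+5\tau\Pi_\fp$. The sum $\sum\Gamma_{x_i}h\Gamma_{x_i}$ vanishes for $h\in S^2_0\fv\oplus S^2_0\fp$, and equals $-5\tau\Pi_\fp$ for $h=\Pi_\fv$. With \eqref{curvature} and \eqref{einstein}, this gives the first two rows, and $\N_\fp$ in the last three.

For $h\in S^2_0\fp$ put $\Sigma h=\sum J_ahJ_a^{-1}$. Then
\[
\N_\fv h=\beta^2(10h-2\Sigma h),\qquad\Ro h=-h+3IhI^{-1}-3\tau\Sigma h .
\]
Anticommutation gives $\Sigma=-3$ on $W_5$ and $\Sigma=1$ on $W_{10}$. The trace of $\Sigma$ on $S^2\fp$ is $-20$, and $\Sigma\Pi_\fp=5\Pi_\fp$. Hence $\Sigma=-1$ on the irreducible module $W_{20}$.

Finally, put $(A\psi)_b=\sum_aJ_aJ_b\psi_a$. On the tensors $h_\psi$, formulas \eqref{gamma} and \eqref{curvature} give
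\[
\N_\fv=5\beta^2,\qquad\N_\fp=13\tau-2\tau A,\qquad\Ro=-\tau+3(\tfrac12-\tau)(A+1).
\]
Since $(A\psi)_b=-2\psi_b-J_b\sum J_a\psi_a$, we have $A=3$ on $W_8$ and $A=-2$ on $W_{32}$.
\end{proof}

\subsection{Large representations}

\begin{lemma}\label{large}
The operator $L$ is positive on the trace-free tensors of every isotypic component with $C\ge32$.
\end{lemma}

\begin{proof}
Write $h=\sum h_j$, where $h_j$ takes values in $W_j$. Since $g_\tau\le8\tau Q$, we have
\begin{equation}\label{casimir}
\|\partial h_j\|^2\ge0.95\,(C-c_j)\|h_j\|^2 .
\end{equation}
Next, $[\Gamma_{e_a},\Pi_\fv]=0$ and $[\Gamma_x,\Pi_\fv]=-\alpha M(x)$. As $\Gamma_X$ is skew, the $W_1$-component of $\Gamma h$ comes only from the terms $[\Gamma_{x_i},h_8]$. Its square norm is therefore at most $7\tau\|h_8\|^2$.

To the $W_1$-component of $\nabla h=\partial h+\Gamma h$ we apply $|a+b|^2\ge\frac23|a|^2-2|b|^2$. To the other components we apply $|a+b|^2\ge\frac12|a|^2-|b|^2$. This gives
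\[
\langle Lh,h\rangle\ge\tfrac23\|\partial h_1\|^2+\tfrac12\sum_{j\ne1}\|\partial h_j\|^2
-\langle(\N+2\Ro)h,h\rangle-7\tau\|h_8\|^2 .
\]
By \eqref{numbers}, \eqref{casimir} and Lemma \ref{table}, the coefficients of $\|h_j\|^2$ satisfy the following bounds.
\[
\begin{array}{l|ccccc}
j&1&8&5&10&14,\,20,\,32\\\hline
\text{derivative terms, at least}&20.2&11.6&11.4&9.5&4.7\\
\text{subtracted terms, at most}&17.4&11&9.5&5.5&1
\end{array}
\]
In each column the first entry exceeds the second.
\end{proof}

\subsection{The adjoint representation}

\begin{lemma}\label{adjoint}
The operator $L$ is invertible on the trace-free tensors of the adjoint isotypic component.
\end{lemma}

\begin{proof}
Fix $\zeta\in\mathfrak g$. At $\gamma\in G$, let $p$ be the $\fp$-component of $\operatorname{Ad}_{\gamma^{-1}}\zeta$. Let
\[
Z=zI+Z_5+Z_{10},\qquad Z_5\in\fv,\quad Z_{10}\in\mathfrak{sp}(2),
\]
be the endomorphism of $\fp$ given by its $\mathfrak k$-component. Then
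\begin{equation}\label{derivatives}
\partial_xp=Zx,\qquad\partial_{e_a}p=-J_ap/4\alpha,\qquad\partial_{e_a}Z=[Z,J_a]/4\alpha .
\end{equation}
By Frobenius reciprocity and Lemma \ref{table}, the component is spanned, as $\zeta$ varies, by
\begin{gather*}
h_1=z(8\Pi_\fv-5\Pi_\fp),\qquad h_5=IZ_5,\qquad h_{10}=IZ_{10},\\
h_8=M(Ip),\qquad h_8'=M(p).
\end{gather*}
These tensors are mutually orthogonal. By Schur orthogonality, the mean square $Q$-norms of the four components of $\operatorname{Ad}_{\gamma^{-1}}\zeta$ are in the ratio $1:5:10:8$. Hence
\begin{equation}\label{norms}
\|h_1\|^2:\|h_5\|^2:\|h_{10}\|^2:\|h_8\|^2=1300:20:40:80 .
\end{equation}

Write $L=-\sum\partial_{E_i}^2+\N-2\Ro+\mathcal C_\fv+\mathcal C_\fp$, where $E_i$ runs through the $e_a$ and the $x_i$, and
\[
\mathcal C_\fv h=-2\sum[\Gamma_{e_a},\partial_{e_a}h],\qquad
\mathcal C_\fp h=-2\sum[\Gamma_{x_i},\partial_{x_i}h].
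\]
The Casimir constants of $K$ on its center, on $\mathfrak{su}(4)$ and on $\fp$ are $0$, $16$ and $10$. So $-\sum\partial_{E_i}^2$ multiplies $z$, $Z_5$, $Z_{10}$ and $p$ by
\[
20,\qquad4+\frac1\tau,\qquad4+\frac1{2\tau},\qquad10+\frac5{16\tau},
\]
respectively.

Put $b=4\beta/\alpha=6-18\tau$. From \eqref{derivatives}, the values of $\Sigma$, and the identity $\sum_aJ_aJ_cJ_a=3J_c$, we obtain
\begin{gather*}
\mathcal C_\fv h_1=0,\qquad\mathcal C_\fv h_5=-bh_{10},\qquad\mathcal C_\fv h_{10}=-2bh_5,\\
\mathcal C_\fv h_8=\tfrac38bh_8,\qquad\mathcal C_\fv h_8'=\tfrac38bh_8' .
\end{gather*}
By \eqref{gamma},
\[
[\Gamma_x,M(\chi)]=2\alpha\langle x,\chi\rangle\Pi_\fv-\alpha\Sigma(x\otimes\chi+\chi\otimes x).
\]
Sum this over $x=x_i$, first with $\chi=IZx_i$ and then with $\chi=Zx_i$. The result is
\[
\mathcal C_\fp h_8=4\alpha(h_1-3h_5+h_{10}),\qquad\mathcal C_\fp h_8'=0 .
\]
The operator $\mathcal C_\fp$ is self-adjoint, and it maps $S^2\fv\oplus S^2\fp$ to $\fv\otimes\fp$. Its remaining values therefore follow from \eqref{norms}.

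We add all the terms and use \eqref{einstein}. This gives $Lh_8'=(4+20\tau)h_8'$ and
\begin{equation}\label{matrix}
\begin{aligned}
Lh_1&=72\tau h_1+65\alpha h_8,\\
Lh_5&=(12-28\tau)h_5-bh_{10}-3\alpha h_8,\\
Lh_{10}&=-2bh_5+(6+6\tau)h_{10}+2\alpha h_8,\\
Lh_8&=4\alpha(h_1-3h_5+h_{10})+(4+20\tau)h_8 .
\end{aligned}
\end{equation}
As a check, $z$ has Laplace eigenvalue $20$, and its trace-free Hessian is proportional to $\frac1{13}h_1+h_5+h_{10}-\alpha h_8$. This tensor is indeed an eigenvector of \eqref{matrix}, with eigenvalue $20\tau=20-2\Lambda$.

The $(h_5,h_{10})$-block of \eqref{matrix} has determinant $48\tau(7-17\tau)\ne0$. After eliminating $h_1$, $h_5$ and $h_{10}$, the last pivot is
\[
4+20\tau-\frac{65}{18}-\frac{3+107\tau}{6(7-17\tau)}>2 .
\]
So \eqref{matrix} is nonsingular.
\end{proof}

\subsection{Proof of Theorem \ref{nondegenerate}}

Consider $g_{\tau_-}$ first. The invariant trace-free tensors form the line $W_1$, on which $L=\N-2\Ro=72\tau-20\ne0$. By Lemmas \ref{large} and \ref{adjoint}, $L$ has no trace-free kernel. As in \eqref{casimir}, the nonzero eigenvalues of $-\Delta$ on functions are at least $0.95\cdot20>2\Lambda$. So $L$ has no kernel on the multiples of the metric either.

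Now let $\tau$ vary, and let $V$ be an irreducible complex representation of $G$. On the $V$-isotypic component, $L$ is given by an endomorphism $L_V(\tau)$ of $\operatorname{Hom}_{\mathfrak h}(V,S^2\fm_{\mathbb C}^*)$. The pair $\mathfrak{sp}_4\oplus\mathfrak{gl}_1\subset\mathfrak{sl}_5$, the spaces $\fv_{\mathbb C}$ and $\fp_{\mathbb C}$, the form $Q$ and the module $V$ are all defined over $\mathbb Q$. The endomorphism $L_V(\tau)$ is built from the bracket and the representation by contractions with $g_\tau$ and $g_\tau^{-1}$. Hence
\[
\det L_V(\tau)\in\mathbb Q[\tau,\tau^{-1}].
\]
This Laurent polynomial does not vanish at $\tau_-$, so it does not vanish at the Galois conjugate $\tau_+$. Thus $\ker L=0$ for $g_{\tau_+}$ as well. \qed

\section{Lens space bundles over $\CP^n$}\label{lens}

Let $(B,g_B)$ be $\CP^n$, $n\ge2$, with K\"ahler form $\omega$, and let $(N,g_N)$ be the round sphere $S^m$, $m=2k+1\ge3$. Normalize both metrics by $\Ric=g$, and put
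\[
g_0=g_B+g_N,\qquad d=2n,\qquad\nu=d-2>0 .
\]
In this section $\Lambda=1$, and integrals are divided by the volume of $g_0$.

\subsection{An equivalent problem on $B\times N$}

Let $\eta$ be the unit $1$-form on $N$ dual to the Hopf field. We apply Section \ref{reduction} to $B\times N$, with the group generated by $\U(n)\times\U(k+1)$ and complex conjugation on $N$. The invariant vector fields are tangent to $B$. The invariant metrics are
\begin{equation}\label{ansatz}
g=\tilde g_B+e^{2v_1}(g_N-\eta^2)+e^{2v_2}\eta^2,
\end{equation}
where $\tilde g_B$, $v_1$ and $v_2$ are $\U(n)$-invariant and defined on $B$. Put
\[
\Y(g,w)=\min_{\Omega\in[\omega]}\int e^{2v_2-w}|\Omega|^2_{\tilde g_B}\,dV_{g_0},\qquad\F_\kappa=\F-\kappa\Y,
\]
where the norm of $2$-forms is scaled so that $|\omega|_{g_B}=1$.

The minimizer is the unique weighted harmonic form in $[\omega]$. It is invariant, and by elliptic theory it depends smoothly on $(g,w)$. The gradient of $\Y$ is an algebraic expression in $g$, $w$ and this form. Both $\F$ and $\Y$ are preserved by the flows of invariant vector fields. So the family $\F_\kappa$ is admissible.

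\begin{lemma}\label{KK}
There is a constant $c_0>0$ such that every critical point of $\F_\kappa$ with $\kappa=c_0(j/\ell)^2$ gives a soliton on $X_{j,\ell}$ with the same potential $f$.
\end{lemma}

\begin{proof}
The manifold $X_{j,\ell}$ is a bundle over $B$ with fiber $N/\Z_\ell$, and its structure group is the Hopf circle. A connection extends $\eta$ to a $1$-form $\hat\eta$ on $X_{j,\ell}$. Its curvature is $c_1(j/\ell)\Omega$, where $c_1\ne0$ is fixed and $\Omega$ can be any form in $[\omega]$.

The isotropy group $\U(k)$ fixes no nonzero vector of $\ker\eta$. Hence the $\U(n)\times\U(k+1)$-invariant metrics on $X_{j,\ell}$ are exactly those obtained from \eqref{ansatz} by replacing $\eta$ with an invariant $\hat\eta$. View $X_{j,\ell}$ as a circle bundle over $B\times\CP^k$. O'Neill's formula shows that this replacement lowers the scalar curvature by $c_0(j/\ell)^2e^{2v_2}|\Omega|^2_{\tilde g_B}$, for some $c_0>0$. It changes no other term of the integrand of \eqref{functional}.

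Choose $\Omega$ to be the minimizer. Then a critical point of $\F_\kappa$ makes \eqref{functional} on $X_{j,\ell}$ stationary under all invariant variations. Since $\rho$ and $\varsigma$ are invariant, they vanish by \eqref{variation}.
\end{proof}

\subsection{The kernel}

Up to scale, the only $\U(n)$-invariant solution of $\Delta\phi=-2\phi$ on $B$ is $|z_0|^2-1/(n+1)$. The function $|z_0|^2$ has distribution $n(1-t)^{n-1}dt$ on $[0,1]$, whose third central moment is positive for $n\ge2$. So we can scale $\phi$ in such a way that the numbers $\mu_i=\int\phi^i$ satisfy
\begin{equation}\label{moments}
\mu_3=2\mu_2/d>0 .
\end{equation}

\begin{lemma}\label{kernel}
The space $\mathcal K$ consists of the pairs
\[
k_{a,b}=\bigl(2a(\phi g_B+\nabla^2\phi)+2b\phi g_N,\ 0\bigr),\qquad a,b\in\mathbb R .
\]
\end{lemma}

\begin{proof}
An invariant tensor has the form $h_B+\psi g_N+\chi(m\eta^2-g_N)$, and $L$ preserves the three types of summand. On trace-free tensors of the round sphere $L$ is positive. So for an element of $\mathcal K$ we have $\chi=0$ and $\psi\in\mathbb R\phi$. Moreover $\operatorname{div}h_B=0$, $Lh_B=0$ and $\tr h_B\in\mathbb R\phi$.

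The tensor $\phi g_B+\nabla^2\phi$ is divergence-free, lies in $\ker L$, and has trace $\nu\phi$. Subtracting a multiple of it from $h_B$ leaves an infinitesimal Einstein deformation of $\CP^n$. By Koiso's theorem \cite{Ko}, every such deformation is zero.
\end{proof}

\subsection{The reduced function}

\begin{proposition}\label{cubic}
For the family $\F_\kappa$, the function $\Phi$ of Proposition \ref{LS} satisfies
\[
\Phi(\kappa,\kappa k_{a,b})=\Phi(\kappa,0)+4\mu_3\kappa^3\Psi(a,b)+O(\kappa^4),
\]
where
\[
\Psi(a,b)=\tfrac13\bigl(2\nu a^3+3mab^2-mb^3\bigr)-\tfrac12\bigl(\nu a^2+\nu(a-b)^2+mb^2\bigr).
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: reduction to a test curve.}
The variations invariant under $\U(n+1)\times\U(k+1)$ form a four-dimensional subspace of $\mathcal S'$. It is preserved by the Hessian of $\F$ and contains the gradient of $\Y$ at $(g_0,0)$. So it contains a unique $y_0$ with $\operatorname{Hess}\F(y_0)=\operatorname{grad}\Y$. Differentiating the equation that defines $y$ gives
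\[
y(\kappa,\kappa k_{a,b})=\kappa y_0+O(\kappa^2).
\]

Let $\gamma(\kappa)$ be any smooth curve of invariant pairs that starts at $(g_0,0)$ with velocity $k_{a,b}+y_0$. The gradient of $\F_\kappa$ at $\gamma(\kappa)$ is $O(\kappa^2)$. Two such curves differ by $O(\kappa^2)$, so
\[
\Phi(\kappa,\kappa k_{a,b})=\F_\kappa(\gamma(\kappa))+O(\kappa^4).
\]
Pulling back $(g,f)$ by the time-$\kappa$ flow of $-a\nabla\phi$ does not change $\F_\kappa$, and it adds $(-2a\nabla^2\phi,-2a\phi)$ to the velocity. We may therefore evaluate $\F_\kappa$ on
\[
g=e^{2u}g_B+e^{2v}\bigl(e^{-2\chi}(g_N-\eta^2)+e^{2(m-1)\chi}\eta^2\bigr),
\]
where, with constants $u_0,v_0,w_0,\chi_0$ describing $y_0$,
\begin{equation}\label{curve}
(u,v,w,\chi)=\kappa\,(u_0+a\phi,\ v_0+b\phi,\ w_0-2a\phi,\ \chi_0).
\end{equation}

\medskip\noindent\textbf{Step 2: the functionals on these metrics.}
Here $f=w+d\cdot u+m\cdot v$. The formulas for the scalar curvature of warped products and of conformal metrics give, after integration by parts,
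\begin{align*}
\F=\int\Bigl[&e^{-2u}\mathcal G+2+2w+d(e^{-2u}-1+2u)\\
&+m(e^{-2v}-1+2v)+r(\chi)e^{-2v}\Bigr]e^{-w}dV_{g_0},
\end{align*}
where
\[
\mathcal G=|\nabla w|^2+2\langle\nabla u,\nabla w\rangle-\nu|\nabla u|^2-m|\nabla v|^2
\]
is computed with $g_B$. The term $r(\chi)$ is the change in the scalar curvature of $N$. It is $O(\chi^2)$, because $g_N$ is Einstein and $\chi$ does not change the volume. Also
\[
\Y=e^{2(m-1)\chi}\min_{\Omega\in[\omega]}\int e^{2v-4u-w}|\Omega|^2_{g_B}\,dV_{g_0}.
\]
Since $\int\phi=0$, the terms of $\F_\kappa$ that contain $\chi_0$ do not depend on $(a,b)$ up to order $\kappa^3$. We omit them. The quadratic and cubic parts of $\F$ are then
\begin{align*}
\F_2&=\int\mathcal G-w^2+2d\,u^2+2mv^2,\\
\F_3&=\int-(2u+w)\mathcal G+\tfrac23w^3-2w(d\,u^2+mv^2)-\tfrac43(d\,u^3+mv^3).
\end{align*}
The constants $u_0,v_0,w_0$ make $\F_2-(2v-4u-w)$ stationary, so
\[
u_0=-\frac1d,\qquad v_0=\frac1{2m},\qquad w_0=\frac12 .
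\]

\medskip\noindent\textbf{Step 3: the coefficient of $\kappa^3$.}
Along \eqref{curve}, the terms of $\F_\kappa$ of order at most $\kappa^2$ do not depend on $(a,b)$. The function $2u+w=\kappa(\frac12-\frac2d)$ is constant, and $\mathcal G=-\kappa^2(\nu a^2+mb^2)|\nabla\phi|^2$, where $\int|\nabla\phi|^2=2\mu_2$. Hence, up to an additive constant,
\begin{equation}\label{F3}
\begin{aligned}
\kappa^{-3}\F_3={}&\tfrac43\mu_3\bigl(2\nu a^3+3mab^2-mb^3\bigr)\\
&-\mu_2\bigl(2(a-b)^2+\tfrac4d(\nu a^2+mb^2)\bigr).
\end{aligned}
\end{equation}

In $\Y$, the exponent is a constant plus $t\phi$, with $t=2\kappa(b-a)$. Write $\Omega=\omega+t\Omega_1$ with $\Omega_1$ exact. Then
\[
\int e^{t\phi}|\Omega|^2=1+t^2\bigl(\tfrac12\mu_2+2\langle\phi\omega,\Omega_1\rangle+\|\Omega_1\|^2\bigr)+O(t^3).
\]
The coefficient of $t^2$ is least when $-\Omega_1$ is the exact part of $\phi\omega$. The form $\phi\omega$ has Hodge eigenvalue $2$, and its codifferential has the same norm as $d\phi$. In our scaling its exact part therefore has square norm $\mu_2/n$. So $-\kappa\Y$ contributes
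\[
-4\mu_2\bigl(\tfrac12-\tfrac2d\bigr)(a-b)^2
\]
to the coefficient of $\kappa^3$, again up to a constant. Adding this to \eqref{F3} and using \eqref{moments} gives $4\mu_3\Psi$.
\end{proof}

\begin{corollary}\label{branch}
For small $\kappa>0$, the functional $\F_\kappa$ has a critical point at distance $O(\kappa)$ from $(g_0,0)$ whose potential is not constant.
\end{corollary}

\begin{proof}
At $a=\frac12$ we have
\[
\Psi_a=-\Psi_b=mb^2+\nu b-\tfrac\nu2,\qquad\Psi_{aa}=0,\qquad\Psi_{ab}=2mb+\nu .
\]
Therefore the equations
\[
a=\tfrac12,\qquad2mb+\nu=\pm\sqrt{\nu^2+2m\nu}
\]
define two nondegenerate critical points of $\Psi$.

The function $\kappa^{-3}\bigl(\Phi(\kappa,\kappa k_{a,b})-\Phi(\kappa,0)\bigr)$ extends smoothly to $\kappa=0$, where it equals $4\mu_3\Psi$. Its nondegenerate critical points persist for small $\kappa$, and by Proposition \ref{LS} they give critical points of $\F_\kappa$. Since $\dot f=\dot w+\frac12\tr h$, the potential is
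\[
f=\text{constant}+\kappa(\nu a+mb)\phi+O(\kappa^2).
\]
Here $\nu a+mb=\pm\frac12\sqrt{\nu^2+2m\nu}\ne0$.
\end{proof}

\section{Proofs of the Main Theorems}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Let $P=\SU(6)/\Sp(3)$ and let $T$ be the diagonal torus of $\SU(6)$. The group $\SU(5)$ acts transitively on $P$ and commutes with the circle generated by $\q^0$. The quotient by this circle is $G/H=B^{13}$, and $T$ acts on it through the maximal torus of $\SU(5)$. So the metrics $g_{\tau_\pm}$ are $T$-invariant. By Theorem \ref{nondegenerate}, Proposition \ref{deform} applies to both, with $\xi_0=\q^0$.

If $\varepsilon$ is small, then $\xi=\q/q_1$ is close to $\q^0$, and $P/\xi=\mathcal B_\q$. We obtain two Einstein metrics on $\mathcal B_\q$. By Lemma \ref{positive}, the sectional curvature of the first lies between two positive constants independent of $\q$, and we rescale it so that $\sec\le1$. The second has a plane of negative curvature, so the two are not homothetic.
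\end{proof}

\begin{proof}[Proof of Corollary \ref{infinite}]
For a positive integer $r$ prime to $6$, put
\[
\q(r)=(-5r-12,\ r,\ r,\ r,\ r+4,\ r+8).
\]
In a partition of the indices into three pairs, the three pair sums add up to zero. So it suffices to check \eqref{free} for disjoint pairs that avoid $q_0$. Their half-sums are
\[
(r,r+2),\qquad(r,r+4),\qquad(r,r+6),\qquad(r+2,r+4),
\]
and each of these is a coprime pair.

Theorem \ref{main} applies for all large $r$. The order of $H^6(\mathcal B_{\q(r)};\Z)$ is $5r^3+O(r^2)$, so infinitely many homotopy types occur. By the theorem of Florit and Ziller recalled in Section 1, none of these spaces is homotopy equivalent to a homogeneous space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{soliton}]
For small $j/\ell$, Lemma \ref{KK} and Corollary \ref{branch} give a soliton on $X_{j,\ell}$ with nonconstant potential. If it were Einstein, then $\Delta f$ would be constant, which on a closed manifold forces $f$ to be constant. It is not K\"ahler, because its dimension $2n+m$ is odd. The manifold is simply connected, being a circle quotient of a simply connected manifold.

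Suppose that the solitons were Riemannian products along a sequence with $j/\ell\to0$. The curvature of the connection in Lemma \ref{KK} is $O(j/\ell)$ in $C^1$. So the curvature tensors converge uniformly to that of $\CP^n\times S^m$, whose only invariant splitting is the obvious one. One factor would thus be even-dimensional with curvature in a fixed positive interval, and the other would have curvature close to a fixed positive constant. Both factors are simply connected, so Klingenberg's injectivity radius estimates bound their volumes from below. But the volume of the soliton is $O(1/\ell)$, a contradiction.

Taking $n=2$ gives every odd dimension at least $7$. For $(n,m)=(2,3)$, the manifold $X_{1,\ell}$ is the sphere bundle of a complex vector bundle over $S^2$ of rank $3$ and degree $\pm3\ell$. For even $\ell$ the underlying real bundle is trivial, so $X_{1,\ell}\cong S^2\times S^5$. These solitons all have $\Lambda=1$ and their volumes tend to zero. Hence infinitely many of them are pairwise non-homothetic.
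\end{proof}

\end{document}
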